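\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kc}{k^\circ}
\newcommand{\Kc}{K^\circ}
\newcommand{\Fc}{F^\circ}

\begin{document}

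\title[Almost local uniformization]{Almost local uniformization and integral cohomology of rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real valuation of a function field can be uniformized up to an arbitrarily small error: there are models on which the Jacobian ideal has arbitrarily small value.
This holds in every dimension and characteristic, and the function field is not extended.
The method is to compare the differentials of a model with those of the valuation ring, one field generator at a time, by means of key polynomials.
As a consequence, the analytic cohomology of the sheaf $\cO^+$ on any smooth proper rigid space over a complete algebraically closed field is almost finitely generated. No semistable model is assumed.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Alterations can replace resolution of singularities for many purposes. They are of much less help for integral questions, where neither the degree nor the different of the alteration can be inverted. In this paper we answer one such question, by constructing nearly smooth models of the function field itself.

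Let $K/k$ be a finitely generated separable field extension of transcendence degree $d$, and let $v:K^\times\to\bR$ be a valuation. Write $\Kc$ and $\kc$ for the valuation rings. A \emph{model} is a finitely generated $\kc$-subalgebra $A\subset\Kc$ with fraction field $K$. Its Jacobian ideal $\Jac(A)$ is the $d$-th Fitting ideal of $\Omega_{A/\kc}$, and we put
\[
v(\Jac(A))=\min\{v(a)\;|\;a\in \Jac(A)\}\geq 0 .
\]
This is N\'eron's measure of the defect of smoothness (cf.\ \cite[\S3.3]{BLR}). It vanishes exactly when $A$ is smooth over $\kc$ at the center of $v$. For a perfect, trivially valued field $k$, the local uniformization problem asks whether every finite subset of $\Kc$ lies in a model with $v(\Jac(A))=0$. In characteristic $p>0$ it is open for $d\geq 4$.
\medbreak

The basic difficulty is already visible for $d=0$. Let $k$ be the completed perfection of $\bF_p((s))$ and let $K=k(y)$ with $y^p-y=1/s$. This is an immediate extension of degree $p$, so no model is smooth at the center of $v$. On the other hand the elements
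\[
x_n=s^{1/p^{n+1}}\big(y-s^{-1/p}-\cdots-s^{-1/p^n}\big)
\quad\text{satisfy}\quad
x_n^p-s^{(p-1)/p^{n+1}}x_n=1 .
\]
Hence $v(\Jac(\kc[x_n]))$ tends to $0$. Our first main result says that this approximate form of smoothness can be reached for all function fields.

\begin{theo}[Almost local uniformization]\label{thm.ALU}
Assume that $k$ is perfect and trivially valued, or that $k$ is algebraically closed. For every finite subset $S\subset\Kc$ and every $\eps>0$ there is a model $A$ with
\[
S\subset A\quad\text{and}\quad v(\Jac(A))<\eps .
\]
\end{theo}

We stress that this falls short of local uniformization: we prove that the infimum is $0$, not that it is attained. It is, however, enough for the following problem.
\medbreak

Let $C$ be an algebraically closed field, complete for a non-trivial real valuation, and let $\fm\subset C^\circ$ be the maximal ideal. For a rigid space $X$ over $C$, let $\cO^+\subset\cO$ be the sheaf of functions bounded by $1$, in the analytic topology. If $X$ is smooth and proper, the $C^\circ$-modules $H^i(X,\cO^+)$ are a canonical integral structure on coherent cohomology, and the question is whether they have any finiteness property. The natural approach is to compare them with the coherent cohomology of a semistable formal model. In positive residue characteristic the existence of such a model is a conjecture.

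A $C^\circ$-module $M$ is called \emph{almost finitely generated} if for every $c\in\fm$ there is a finitely generated submodule $M'\subset M$ with $cM\subset M'$.

\begin{theo}\label{thm.fin}
Let $X$ be a smooth proper rigid space over $C$. For all $i\geq 0$ and all $0\neq\pi\in\fm$, the modules $H^i(X,\cO^+)$ and $H^i(X,\cO^+/\pi)$ are almost finitely generated.
\end{theo}

There is no restriction on the dimension or on the characteristics of $C$ and its residue field. We do not know whether the word ``almost'' can be removed.
\bigskip

We now compare these statements with earlier work. On local uniformization the following is known:
\begin{itemize}
\item
It holds in characteristic $0$ (Zariski \cite{Za}), in dimension $\leq 3$ (Abhyankar, Cossart--Piltant \cite{CP}), and for Abhyankar valuations (Knaf--Kuhlmann \cite{KK}).
\item
It holds after a finite extension of $K$ (de Jong \cite{dJ}), which can be taken of degree prime to a given prime $\ell\neq p$ (Gabber \cite{ILO}) or purely inseparable (Temkin \cite{Te1}). The version for Berkovich spaces in \cite{Te3} also extends the function field.
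\item
Under the assumptions of Theorem \ref{thm.ALU}, the cotangent complex of $\Kc/\kc$ is a flat module in degree $0$, as local uniformization would imply (Gabber--Ramero \cite[\S6.5]{GR}). This is a statement about the union of all models and gives no bound for any single one.
\end{itemize}
On the cohomology of $\cO^+$ the following is known:
\begin{itemize}
\item
For polydiscs the higher cohomology is killed by $\fm$ (see van der Put \cite{vdP}). For a smooth affinoid it is killed by some non-zero element of $C^\circ$ (Bartenwerfer \cite{Ba}, see also Kerz--Saito--Tamme \cite{KST}). Thus the torsion is bounded, but nothing is said about its number of generators.
\item
For $C\supset\bQ_p$ and the \emph{\'etale} topology, the cohomology of $\cO^+/p$ on a smooth proper space is almost finitely generated (Scholze \cite[\S5]{Sch}, see also Zavyalov \cite{Zv}). The proof uses perfectoid covers, which are not available in the analytic topology.
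\end{itemize}
To our knowledge Theorems \ref{thm.ALU} and \ref{thm.fin} are new in arbitrary dimension in positive residue characteristic.
\bigskip

Let us describe the proofs. The Jacobian ideal behaves badly in towers of fields, because a smooth variety can be very singular relative to an intermediate field. We therefore study instead the kernel
\[
N(A)=\ker\big(\Omega_{A/\kc}\otimes_A\Kc\to\Omega_{\Kc/\kc}\big),
\]
which has a real-valued length $\ell(N(A))$. The main point is that this kernel can be made small over \emph{any} base field.

\begin{theo}[see Theorem \ref{thm.kernel}]\label{thm.kernel.intro}
For every finitely generated separable extension $K/k$ of valued fields, every finite $S\subset\Kc$ and every $\eps>0$, there is a model $A\supset S$ with $\ell(N(A))<\eps$.
\end{theo}

This statement passes through towers, so it suffices to treat $K=k(t)$. There we approximate the valuation ring by complete intersections of triangular shape, built from key polynomials. The shape shows that a relation between differentials of polynomials of degree $\leq n$ already follows, up to an arbitrarily small error, from the Leibniz rule in degree $\leq n$. Theorem \ref{thm.ALU} then follows because $\Omega_{\Kc/\kc}$ is torsion free.

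Key polynomials are due to MacLane \cite{ML} and Vaqui\'e \cite{Va}. We use a variant of the definition of Novacoski--Spivakovsky \cite{NS}, and Lemma \ref{lem.key} is a form of standard facts of that theory, reproved here. Presentations of valuation rings by triangular equations or complete intersections appear in work of Teissier \cite{Tei} and Popescu \cite{Po}. Measuring differentials of valuation rings by lengths follows Gabber--Ramero \cite[\S6.3]{GR} and Temkin \cite{Te2}.

To pass to cohomology we show that $\fm\cdot\Jac(A)$ annihilates the higher cohomology of $\cO^+$ on the affinoid attached to $A$. This is a sharp form of Bartenwerfer's theorem, proved by a trace argument in the spirit of Lipman--Sathaye \cite{LS}. Combined with Theorem \ref{thm.ALU} it gives:

\begin{theo}[Local almost acyclicity]\label{thm.acyclic}
Let $X$ be a smooth $C$-analytic space in the sense of Berkovich, let $U$ be a compact strictly analytic neighborhood of a point $x\in X$, and let $c\in\fm$. There is a compact strictly analytic neighborhood $U'\subset U$ of $x$ such that the restriction maps
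\[
H^i(U,\cO^+)\to H^i(U',\cO^+),\qquad H^i(U,\cO^+/\pi)\to H^i(U',\cO^+/\pi)
\]
are killed by $c$ for all $i>0$ and all $0\neq\pi\in\fm$.
\end{theo}

Theorem \ref{thm.fin} follows from this by the Cartan--Serre method of nested coverings, in the form used in \cite[\S5]{Sch}.
\bigskip

In \S\ref{defect} we introduce the kernel $N(A)$, restate Theorem \ref{thm.kernel.intro} and deduce Theorem \ref{thm.ALU} from it. Triangular algebras are constructed in \S\ref{key}, and their differentials are studied in \S\ref{diff}. The proof of Theorem \ref{thm.kernel.intro} is completed in \S\ref{proof}. In \S\ref{jacobian} we relate the Jacobian ideal to cohomology and prove Theorem \ref{thm.acyclic}. Theorem \ref{thm.fin} is proved in \S\ref{finiteness}.

\section{Differentials of models}\label{defect}

\noindent
All valuations are written additively, take values in $\bR$, and may be trivial. The value group is thus trivial, discrete or dense. A flat algebra of finite type over a valuation ring is finitely presented \cite[Tag 053E]{St}. In particular this holds for models.

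Let $V$ be the valuation ring of a valued field. A finitely presented torsion $V$-module is isomorphic to a finite sum $\bigoplus V/(a_i)$. Its length $\ell=\sum v(a_i)$ is additive in short exact sequences. Finitely generated submodules of finitely presented $V$-modules are finitely presented. For a torsion submodule $N$ of a finitely presented module $M$, we let $\ell(N)$ be the supremum of the lengths of the finitely generated submodules of $N$. The following properties follow at once by passing to finitely generated submodules:
\begin{itemize}
\item[$(L1)$]
If $N'\to N\to N''$ is an exact sequence of such modules, then $\ell(N)\leq\ell(N')+\ell(N'')$.
\item[$(L2)$]
The length is unchanged by extension of scalars to the valuation ring of a valued extension field.
\item[$(L3)$]
If $M$ is generated by $m$ elements and $cN=0$ with $0\neq c\in V$, then $\ell(N)\leq m\,v(c)$.
\end{itemize}

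\begin{defi}\label{def.P}
Let $K/k$ be a finitely generated extension of valued fields. For a model $A$ put
\[
N(A)=\ker\big(\Omega_{A/\kc}\otimes_A\Kc\to\Omega_{\Kc/\kc}\big).
\]
This is a torsion submodule of a finitely presented $\Kc$-module. We consider the following condition:
\begin{quote}
$\mathbf{(P)}_{K/k}$: For every finite $S\subset\Kc$ and every $\eps>0$ there is a model $A\supset S$ with $\ell(N(A))<\eps$.
\end{quote}
\end{defi}

\begin{theo}\label{thm.kernel}
Condition $\mathbf{(P)}_{K/k}$ holds whenever $K/k$ is separable.
\end{theo}

The proof is given in \S\ref{proof}. We use the following results from \cite[6.5.8, 6.5.20, 6.5.21]{GR}.

\begin{theo}[Gabber--Ramero]\label{thm.GR}
Let $K/k$ be an extension of valued fields.
\begin{itemize}
\item[(1)]
The $\Kc$-module $H_1(\mathbb{L}_{\Kc/\kc})$ is torsion free. In particular it vanishes if $K/k$ is separable.
\item[(2)]
If $k$ is algebraically closed, or perfect and trivially valued, then $\Omega_{\Kc/\kc}$ is torsion free.
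\end{itemize}
\end{theo}

\noindent
{\it Proof of Theorem \ref{thm.ALU}, assuming Theorem \ref{thm.kernel}.}
Since $k$ is perfect, $K/k$ is separable. Take $A\supset S$ with $\ell(N(A))<\eps$ and write
\[
\Omega_{A/\kc}\otimes_A\Kc\simeq (\Kc)^d\oplus\bigoplus_i\Kc/(a_i),\qquad a_i\neq 0 .
\]
Fitting ideals commute with base change, so $v(\Jac(A))=\sum v(a_i)$. By Theorem \ref{thm.GR}(2) the torsion submodule equals $N(A)$. Hence $v(\Jac(A))=\ell(N(A))<\eps$. $\square$
\medbreak

The rest of this section contains two formal properties of $N(A)$.

\begin{lem}\label{lem.adjoin}
Let $A$ be a model, let $0\neq g\in A$, and let $s_1,\dots,s_m\in\Kc$ satisfy $gs_j\in A$. Then $A'=A[s_1,\dots,s_m]$ satisfies
\[
\ell(N(A'))\leq\ell(N(A))+m\,v(g).
\]
\end{lem}
\begin{proof}
The sequence $N(A)\to N(A')\to\Omega_{A'/A}\otimes\Kc$ is exact. The last module is generated by the $ds_j$ and killed by $g$. Apply $(L1)$ and $(L3)$.
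\end{proof}

\begin{prop}\label{prop.tower}
Let $k\subset F\subset K$ be finitely generated extensions of valued fields with $K/F$ separable. Then $\mathbf{(P)}_{F/k}$ and $\mathbf{(P)}_{K/F}$ imply $\mathbf{(P)}_{K/k}$.
\end{prop}
\begin{proof}
Choose a model $B=\Fc[x_1,\dots,x_m]$ of $K/F$ with $\ell(N(B))<\eps/2$, such that $S$ is among the $x_j$. The ideal of relations between the $x_j$ over $\Fc$ has finitely many generators. Choose a model $A_0$ of $F/k$ which contains their coefficients and has $\ell(N(A_0))<\eps/2$. Put $A=A_0[x_1,\dots,x_m]$.

The relations between the $x_j$ over $A_0$ are relations over $\Fc$, and they include the chosen generators. Therefore $\Omega_{A/A_0}\otimes\Kc=\Omega_{B/\Fc}\otimes\Kc$, and we get a commutative diagram with exact rows
\[
\begin{CD}
@. \Omega_{A_0/\kc}\otimes\Kc @>>> \Omega_{A/\kc}\otimes\Kc @>>> \Omega_{B/\Fc}\otimes\Kc\\
@. @VVV @VVV @VVV\\
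0 @>>> \Omega_{\Fc/\kc}\otimes\Kc @>>> \Omega_{\Kc/\kc} @>>> \Omega_{\Kc/\Fc}.
\end{CD}
\]
The zero on the left comes from Theorem \ref{thm.GR}(1). As $\Kc$ is flat over $\Fc$, the kernels form an exact sequence
\[
N(A_0)\otimes_{\Fc}\Kc\to N(A)\to N(B).
\]
By $(L1)$ and $(L2)$ we have $\ell(N(A))<\eps$.
\end{proof}

\section{Key polynomials and triangular algebras}\label{key}

\noindent
In this section and the next, $k$ has dense value group, and $t$ is an element of a complete algebraically closed valued extension $E$ of $k$. It may be algebraic over $k$. For $f\in E[T]$ we write $v(f)=v(f(t))\in\bR\cup\{\infty\}$, and we put
\[
R=\{f\in k[T]\;|\;v(f)\geq 0\},\qquad R_n=\{f\in R\;|\;\deg f\leq n\}.
\]

Let $\gamma\in\bR$ and $0\neq f=\sum a_j(T-t)^j\in E[T]$. Put $w_\gamma(f)=\min_j(v(a_j)+j\gamma)$, and let $\nu_\gamma(f)$ be the largest index at which the minimum is attained. Then $w_\gamma$ is a valuation and $\nu_\gamma(fg)=\nu_\gamma(f)+\nu_\gamma(g)$. Factoring $f$ into linear factors, we find
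\begin{equation}\label{eq.roots}
\nu_\gamma(f)=\#\{\alpha\;|\;v(t-\alpha)\geq\gamma\},\qquad
v(f)-w_\gamma(f)=\sum_\alpha\max\big(v(t-\alpha)-\gamma,\,0\big),
\end{equation}
where $\alpha$ runs over the roots of $f$ with multiplicities. Put
\[
\rho(f)=\max_\alpha v(t-\alpha),\qquad
\rho_n=\sup\{\rho(f)\;|\;0\neq f\in k[T],\ \deg f\leq n\}.
\]
Here $\rho(f)=-\infty$ for constant $f$, so that $-\infty=\rho_0<\rho_1\leq\rho_2\leq\cdots\leq\infty$.

\begin{defi}
A \emph{key polynomial} is a monic $Q\in k[T]$ of some degree $n\geq 1$ with $\rho_{n-1}<\rho(Q)<\infty$.
\end{defi}

\begin{lem}\label{lem.key}
Let $Q$ be a key polynomial of degree $n$ and put $\gamma=\rho(Q)$.
\begin{itemize}
\item[(1)]
Let $0\neq f=\sum a_jQ^j$ with $a_j\in k[T]$ of degree $<n$. Then
\[
w_\gamma(f)=\min_j\big(v(a_j)+jv(Q)\big),
\]
and $\nu_\gamma(f)=j_0\,\nu_\gamma(Q)$, where $j_0$ is the largest index attaining this minimum.
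\item[(2)]
Let $Q'$ be a key polynomial of degree $n'>n$. Then $e=n'/n$ is an integer, and
\[
Q'=Q^e+\sum_{j<e}a_jQ^j\quad\text{with}\quad\deg a_j<n,\quad v(a_j)\geq(e-j)v(Q).
\]
\end{itemize}
\end{lem}
\begin{proof}
(1) If $a_j\neq 0$, then $\rho(a_j)<\gamma$. By \eqref{eq.roots} the term $a_jQ^j$ has $w_\gamma=v(a_j)+jv(Q)$ and $\nu_\gamma=j\,\nu_\gamma(Q)$, and $\nu_\gamma(Q)>0$. So in the coefficient of $(T-t)^{j_0\nu_\gamma(Q)}$ in $f$, the contribution of $a_{j_0}Q^{j_0}$ has strictly smaller value than all the others. This gives both assertions.

(2) Let $\hat k$ be the closure of $k$ in $E$. A key polynomial is irreducible over $\hat k$. Indeed, otherwise some proper monic factor has the same value of $\rho$. By continuity of roots, a close approximation of this factor in $k[T]$ has $\rho$ at least as large, contrary to the definition.

We have $\rho(Q')>\rho_{n'-1}\geq\gamma$. Choose roots $\alpha$ of $Q$ and $\alpha'$ of $Q'$ with $v(t-\alpha)\geq\gamma$ and $v(t-\alpha')\geq\gamma$. Let $G$ be the automorphism group of the splitting field of $QQ'$ over $\hat k$. It preserves $v$, so $v(\sigma\alpha-\sigma\alpha')\geq\gamma$ for all $\sigma\in G$. Hence
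\[
v(t-\sigma\alpha)\geq\gamma\iff v(t-\sigma\alpha')\geq\gamma .
\]
By irreducibility, the proportion of $\sigma\in G$ with this property equals both $\nu_\gamma(Q)/n$ and $\nu_\gamma(Q')/n'$. Applying (1) to $f=Q'$ gives $j_0=n'/n$. As $Q'$ is monic of degree $j_0n$, we have $a_{j_0}=1$, and (2) follows.
\end{proof}

Let $1=n_0<n_1<\dots<n_r$ be integers such that each $e_i=n_{i+1}/n_i$ is an integer. Give the variable $X_i$ the weight $n_i$. A monomial $X_0^{m_0}\cdots X_r^{m_r}$ is \emph{standard} if $m_i<e_i$ for all $i<r$. Each non-negative integer is the weight of exactly one standard monomial.

\begin{defi}\label{def.triangular}
A subalgebra $B=\kc[x_0,\dots,x_r]\subset R$ is \emph{triangular} of type $(n_0,\dots,n_r)$ if $\deg x_i=n_i$ and
\[
x_i^{e_i}=\beta_ix_{i+1}+P_i(x_0,\dots,x_i)\qquad(0\leq i<r),
\]
where $0\neq\beta_i\in\kc$ and $P_i$ is a $\kc$-linear combination of standard monomials of weight $<n_{i+1}$.
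\end{defi}

\begin{prop}\label{prop.exist}
Let $D\geq 1$, let $\Phi\subset R_D$ be finite, and let $c\in k^\times$ with $v(c)>0$. Let $1=n_0<\dots<n_r$ be the integers $m\leq D$ with $\rho_{m-1}<\rho_m$. Then there is a triangular algebra of type $(n_0,\dots,n_r)$ which contains $c\Phi$ and $cR_{n_r-1}$.
\end{prop}
\begin{proof}
Note that $\rho_{n_i}<\infty$ for $i<r$. Fix a small $\theta>0$. We choose key polynomials $Q_i$ of degree $n_i$ and put $\gamma_i=\rho(Q_i)$.
\begin{itemize}
\item
If $\rho_{n_i}<\infty$, we take $\gamma_i\geq\rho_{n_i}-\theta$.
\item
If $\rho_{n_r}=\infty$, there are key polynomials of degree $n_r$ with arbitrarily large $\rho$ (add a small constant to a polynomial vanishing at $t$ if necessary). We take $\gamma_r\geq\rho_{n_r-1}+1$ so large that $w_{\gamma_r}(f)\geq -D\theta$ for all $f\in\Phi$. This is possible since $w_\gamma(f)\to v(f)$ as $\gamma\to\infty$.
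\end{itemize}
By \eqref{eq.roots} we have in all cases
\begin{equation}\label{eq.error}
\begin{aligned}
w_{\gamma_i}(f)&\geq v(f)-D\theta &&\text{for } i<r \text{ and } \deg f<n_{i+1},\\
w_{\gamma_r}(f)&\geq -D\theta &&\text{for } f\in\Phi .
\end{aligned}
\end{equation}
By Lemma \ref{lem.key}(2) the $e_i=n_{i+1}/n_i$ are integers.

Put $\sigma_{-1}=0$. Since $v(k^\times)$ is dense, we can choose successively $b_i\in k^\times$ such that $x_i=Q_i/b_i$ has value $\eta_i$ with
\[
\sigma_{i-1}<\eta_i<\sigma_{i-1}+\theta,\qquad\text{and we put}\quad\sigma_i=\sigma_{i-1}+D(\eta_i+\theta).
\]
All $\eta_i$ and $\sigma_i$ are bounded by $\theta$ times a constant depending only on $D$. The differences $\gamma_{i+1}-\gamma_i$ stay bounded away from $0$ as $\theta\to 0$. So for small $\theta$ we have
\begin{equation}\label{eq.small}
\sigma_r\leq v(c),\qquad\eta_{i+1}\leq\gamma_{i+1}-\gamma_i .
\end{equation}
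Let $M_i$ be the $\kc$-span of the standard monomials in $x_0,\dots,x_i$, with $M_{-1}=\kc$. Put $n_{r+1}=D+1$.

\begin{claim}\label{claim.span}
Let $f\in k[T]$ have degree $<n_{i+1}$.
\begin{itemize}
\item[$(a)$]
If $0\leq i\leq r$ and $w_{\gamma_i}(f)\geq\sigma_i-D\theta$, then $f\in M_i$.
\item[$(b)$]
If $-1\leq i<r$ and $v(f)\geq\sigma_i$, then $f\in M_i$.
\end{itemize}
\end{claim}

Assertion $(b)$ is clear for $i=-1$, and $(a)$ implies $(b)$ for the same $i$ by \eqref{eq.error}. To prove $(a)$, assume $(b)$ for $i-1$ and write $f=\sum a_jQ_i^j=\sum(a_jb_i^j)x_i^j$ with $\deg a_j<n_i$. Here $j\leq D$, and $j<e_i$ if $i<r$. By Lemma \ref{lem.key}(1),
\[
v(a_jb_i^j)\geq w_{\gamma_i}(f)-j\eta_i\geq\sigma_{i-1}.
\]
Hence $a_jb_i^j\in M_{i-1}$, and the claim follows by induction.
\medbreak

By the claim, \eqref{eq.error} and \eqref{eq.small}, the algebra $B=\kc[x_0,\dots,x_r]$ contains $c\Phi$ and $cR_{n_r-1}$. It remains to check that it is triangular. Expand $Q_{i+1}$ in powers of $Q_i$ as in Lemma \ref{lem.key}(2) and divide by $b_i^{e_i}$. With $\beta_i=b_{i+1}/b_i^{e_i}$ we get
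\[
\beta_ix_{i+1}=x_i^{e_i}+\sum_{j<e_i}(a_jb_i^{j-e_i})\,x_i^j,\qquad
v(a_jb_i^{j-e_i})\geq(e_i-j)\eta_i>\sigma_{i-1}.
\]
So the coefficients lie in $M_{i-1}$ by Claim \ref{claim.span}$(b)$. Finally $w_{\gamma_i}(Q_{i+1})=e_iv(Q_i)$, and \eqref{eq.roots} gives
\[
v(\beta_i)+\eta_{i+1}=v(Q_{i+1})-w_{\gamma_i}(Q_{i+1})+e_i\eta_i\geq\gamma_{i+1}-\gamma_i .
\]
Thus $\beta_i\in\kc$ by \eqref{eq.small}.
\end{proof}

\section{Differentials of triangular algebras}\label{diff}

\noindent
We keep the notation of \S\ref{key} and put $F=k(t)$, $V=\Fc$. For $f\in R$ let
\[
\delta f=f(T)-f(t)\in F[T].
\]
For a $\kc$-subalgebra $B\subset R$, let $J(B)\subset F[T]$ be the $V$-span of the $\delta f$ with $f\in B$. The ring $B\otimes_{\kc}V$ is flat over $\kc$, so it embeds in $F[T]$. Under this embedding $J(B)$ is the kernel of the evaluation $B\otimes V\to V$ at $t$. Consequently
\[
\Omega_{B/\kc}\otimes_BV=J(B)/J(B)^2 .
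\]
Let $J_n$ be the $V$-span of the $\delta f$ with $f\in R_n$, and put
\[
\Lambda_n=\sum_{a+b\leq n}J_aJ_b .
\]
Since $J_0=0$, only the modules $J_a$ with $a\leq n-1$ enter in $\Lambda_n$. The identity
\[
\delta f\cdot\delta g=\delta(fg)-f(t)\,\delta g-g(t)\,\delta f
\]
shows that $J_aJ_b\subset J_{a+b}$.

\begin{lem}\label{lem.triangular}
Let $B$ be triangular. If $\xi\in J(B)^2$ has degree $\leq n$ in $T$, then $\xi\in\Lambda_n$.
\end{lem}
\begin{proof}
Put $\Theta_i=X_i^{e_i}-\beta_iX_{i+1}-P_i$. The algebra $V[X_0,\dots,X_r]/(\Theta_0,\dots,\Theta_{r-1})$ is spanned by the standard monomials. Indeed, replacing $X_i^{e_i}$ by $\beta_iX_{i+1}+P_i$ lowers either the weight, or the total degree at constant weight. The standard monomials map to polynomials in $T$ of pairwise distinct degrees. Hence this algebra is isomorphic to $B\otimes V$, and they form a basis.

Put $Y_i=X_i-x_i(t)$, so that $Y_i$ maps to $y_i=\delta x_i$. The standard monomials in the $y_i$ form a basis as well, and the degree in $T$ of such a monomial is its weight. Write
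\[
\Theta_i=L_i+H_i,
\]
where $L_i$ is linear in $Y$, and $H_i$ is a $V$-linear combination of monomials in $Y$ of total degree $\geq 2$ and weight $\leq n_{i+1}$. The form $L_i+\beta_iY_{i+1}$ involves only $Y_0,\dots,Y_i$.

Expand $\xi$ in the standard monomials in $y$. Only weights $\leq n$ occur, and there is no constant term. So $\xi=\sum\lambda_iy_i+\xi'$, where $\lambda_i=0$ if $n_i>n$, and $\xi'$ is a combination of monomials of total degree $\geq 2$ and weight $\leq n$. Since $\sum\lambda_iy_i\in J(B)^2$, the form $\sum\lambda_iY_i$ lies in the ideal $(Y)^2+(\Theta_0,\dots,\Theta_{r-1})$. Taking linear parts, we get
\[
\sum\lambda_iY_i=\sum\mu_iL_i\quad\text{with }\mu_i\in V .
\]
If $i$ is the largest index with $\mu_i\neq 0$, then $\lambda_{i+1}=-\mu_i\beta_i\neq 0$, so $n_{i+1}\leq n$. Thus
\[
\xi=\xi'-\sum\mu_iH_i(y)
\]
is a $V$-linear combination of monomials in $y$ of total degree $\geq 2$ and weight $\leq n$. Each of these lies in $\Lambda_n$, because $y_i\in J_{n_i}$ and $J_aJ_b\subset J_{a+b}$.
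\end{proof}

\begin{prop}\label{prop.degree}
If $\xi\in J(R)^2$ has degree $\leq n$ in $T$, then $c\,\xi\in\Lambda_n$ for every $c\in k$ with $v(c)>0$.
\end{prop}
\begin{proof}
Write $\xi$ as a $V$-linear combination of products $\delta f\cdot\delta g$, with $f,g$ in a finite set $\Phi\subset R$. Choose $c'\in k$ with $0<2v(c')\leq v(c)$. By Proposition \ref{prop.exist} there is a triangular algebra $B\supset c'\Phi$. Then $c\,\xi\in J(B)^2$, and Lemma \ref{lem.triangular} applies.
\end{proof}

\begin{coro}\label{cor.degree}
Let $B\subset R$ be a $\kc$-subalgebra containing $cR_{n-1}$, where $c\in k$ and $v(c)>0$. If $\xi\in J(R)^2$ has degree $\leq n$ in $T$, then $c^3\xi\in J(B)^2$.
\end{coro}
\begin{proof}
We have $c\,\xi\in\Lambda_n$ and $c^2\Lambda_n\subset J(B)^2$.
\end{proof}

\section{Proof of almost local uniformization}\label{proof}

\noindent
We prove Theorem \ref{thm.kernel}. A finitely generated separable extension is a tower of simple transcendental extensions followed by a finite separable one. By Proposition \ref{prop.tower} it suffices to prove $\mathbf{(P)}_{F/k}$ for these two kinds of extensions $F/k$. This is done in the next three lemmas. We write $V=\Fc$.

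\begin{lem}\label{lem.discrete}
Assume that the valuation of $k$ is trivial or discrete, and that $F/k$ is simple transcendental or finite separable. Then $\mathbf{(P)}_{F/k}$ holds.
\end{lem}
\begin{proof}
We find for each $S$ a localization $L\subset V$ of a model such that $S\subset L$ and $\Omega_{L/\kc}\otimes V\to\Omega_{V/\kc}$ is injective. Adjoining $S$ to the model does not change $L$, so this gives $N(A)=0$.

If $F/k$ is finite separable, the integral closure of $\kc$ in $F$ is finite over $\kc$, and $L=V$ is a localization of it.

Let $F=k(t)$ be transcendental. We may assume $t\in V$. The localization $L_0$ of $\kc[t]$ at the center of $v$ is regular of dimension $\leq 2$. If its dimension is $\leq 1$, then $L_0=V$. Otherwise let $L_0\subset L_1\subset\cdots$ be the finite or infinite sequence of quadratic transforms along $v$. Its union is $V$ by a theorem of Abhyankar \cite[Proposition 3 and Lemma 12]{Ab}. The ring $L_{j+1}$ is a localization of $L_j[Z]/(xZ-y)$ for regular parameters $x,y$ of $L_j$. So $\Omega_{L_{j+1}/\kc}\otimes V$ is the quotient of $(\Omega_{L_j/\kc}\otimes V)\oplus V\,dZ$ by a single element, whose $dZ$-coefficient is $x\neq 0$. Hence all transition maps between the modules $\Omega_{L_j/\kc}\otimes V$ are injective, and we take $L=L_j$ for large $j$.
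\end{proof}

In the remaining cases, for a $\kc$-subalgebra $A\subset V$ we let $I(A)$ be the kernel of the multiplication $A\otimes_{\kc}V\to V$. We regard it as a subset of $F\otimes_kF$. It is the $V$-span of the elements $a\otimes 1-1\otimes a$, and for a model $A$ we have
\begin{equation}\label{eq.N}
N(A)=\big(I(A)\cap I(V)^2\big)/I(A)^2 .
\end{equation}

\begin{lem}\label{lem.transc}
Assume that $k$ has dense value group and that $F=k(t)$ is transcendental. Then $\mathbf{(P)}_{F/k}$ holds.
\end{lem}
\begin{proof}
We identify $k[T]$ with $k[t]$ and $F[T]$ with $k[t]\otimes_kF$. Then $I(B)=J(B)$ for $B\subset R$. Any finite subset $\Sigma\subset V$ has a common denominator in $k[t]$, which we can rescale by an element of $k^\times$. So there are non-zero $g\in R$ of arbitrarily small value with $g\Sigma\subset R$.

\begin{claim}\label{claim.denom}
If $\xi\in J(R)\cap I(V)^2$, then $c\,\xi\in J(R)^2$ for every $c\in k$ with $v(c)>0$.
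\end{claim}

Indeed, $\xi$ is a $V$-linear combination of products $\delta s\cdot\delta s'$ with $s,s'$ in a finite set $\Sigma\subset V$, where $\delta s=s\otimes 1-1\otimes s$. Choose $g$ as above with $4v(g)\leq v(c)$. For $s=f/g\in\Sigma$ we have
\[
g(T)g(t)\,\delta s=g(t)\,\delta f-f(t)\,\delta g\in J(R).
\]
Thus $g(T)^2g(t)^2\xi\in J(R)^2$. Since $g(T)^2-g(t)^2$ and $\xi$ both lie in $J(R)$, we get $g(t)^4\xi\in J(R)^2$. This proves the claim.
\medbreak

Let $S\subset V$ have $m$ elements. Choose $0\neq g\in R$ with $gS\subset R$ and $m\,v(g)<\eps/2$. Choose $D\geq 1$ such that $\Phi=\{g\}\cup gS$ lies in $R_D$. Then choose $c\in k$ with $0<(4D+m)v(c)<\eps/2$. Let $B=\kc[x_0,\dots,x_r]$ be given by Proposition \ref{prop.exist}, and put $n=n_r$. Since $x_0$ has degree $1$, $B$ is a model. It has at most $D$ generators.

An element of $N(B)$ is represented by some $\xi=\sum\lambda_i\,\delta x_i\in I(V)^2$, which has degree $\leq n$ in $T$. By Claim \ref{claim.denom} and Corollary \ref{cor.degree} we have $c^4\xi\in J(B)^2$. So $c^4$ kills $N(B)$, and $\ell(N(B))\leq 4D\,v(c)$ by $(L3)$. The algebra $B$ contains $cg$ and $cgS$. By Lemma \ref{lem.adjoin} the model $A=B[S]$ satisfies
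\[
\ell(N(A))\leq 4D\,v(c)+m\,v(cg)<\eps .\qedhere
\]
\end{proof}

\begin{lem}\label{lem.finite}
Assume that $k$ has dense value group and that $F/k$ is finite separable. Then $\mathbf{(P)}_{F/k}$ holds.
\end{lem}
\begin{proof}
First assume that $k$ is complete. Write $F=k(t)$, and let $G\in k[T]$ be the minimal polynomial of $t$, of degree $n$. Then $\rho_n=\infty$, and $\rho_{n-1}<\infty$ by Krasner's lemma. Evaluation at $t$ maps $R$ onto $V$, and $F\otimes_kF=F[T]/(G)$. Lift $S$ to a set $\Phi\subset R_n$ with $m$ elements. Choose $c\in k$ with $0<(3n+m)v(c)<\eps$. Proposition \ref{prop.exist} with $D=n$ gives $B=\kc[x_0,\dots,x_r]$ with $n_r=n$. Let $A_0$ be its image in $V$. Then $I(A_0)$ and $I(V)$ are the images of $J(B)$ and $J(R)$.

By \eqref{eq.N}, an element of $N(A_0)$ is represented by some
\[
\xi=\sum\lambda_i\,\delta x_i\in J(R)^2+G\cdot F[T].
\]
We have $G/b=\delta(G/b)\in J(R)$ for all $b\in k^\times$. Every $h\in F[T]$ with $h(t)=0$ satisfies $bh\in J(R)$ for some $b\in k^\times$, so $Gh=(G/b)(bh)\in J(R)^2$. Hence $\xi-\lambda G\in J(R)^2$ for some $\lambda\in F$. This element has degree $\leq n$, so $c^3(\xi-\lambda G)\in J(B)^2$ by Corollary \ref{cor.degree}. Therefore $c^3$ kills $N(A_0)$. By $(L3)$ and Lemma \ref{lem.adjoin},
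\[
\ell(N(A_0[S]))\leq(3n+m)v(c)<\eps .
\]

In general write $F\otimes_k\hat k=F_1\times\dots\times F_q$, where $F_1$ is the completion of $F$ at $v$. The ring $V$ is a localization of the integral closure of $\kc$ in $F$. By Lemma \ref{lem.adjoin}, applied with $v(g)=0$, we may assume that $S$ is integral over $\kc$. Choose models $A_j$ of $F_j/\hat k$ containing the image of $S$, with $\ell(N(A_1))<\eps$. They are finite over $\hat k^\circ$, so $\hat A=\prod A_j$ is a free $\hat k^\circ$-module which spans $F\otimes\hat k$. Since $F$ is dense in $F\otimes\hat k$, the module $\hat A$ has a basis contained in $F$. Hence $A=F\cap\hat A$ is a model containing $S$, and $A\otimes_{\kc}\hat k^\circ=\hat A$. It follows that
\[
\Omega_{A/\kc}\otimes_AF_1^\circ=\Omega_{A_1/\hat k^\circ}\otimes_{A_1}F_1^\circ
\quad\text{and}\quad
N(A)\otimes_VF_1^\circ\subset N(A_1).
\]
By $(L2)$ we get $\ell(N(A))<\eps$.
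\end{proof}

This proves Theorem \ref{thm.kernel}, and with it Theorem \ref{thm.ALU}.

\section{The Jacobian ideal and local acyclicity}\label{jacobian}

\noindent
From now on $C$ is as in the introduction, with residue field $\kappa$. We write $\bB^d$ for the closed unit polydisc. By a \emph{domain} we mean a compact strictly analytic domain in a Berkovich space. Its cohomology is that of the associated quasi-compact rigid space. We use the following results (\cite[Theorem 3.15]{vdP}, \cite{Ba}).

\begin{theo}[van der Put, Bartenwerfer]\label{thm.vdP}
Let $i>0$.
\begin{itemize}
\item[(1)]
The sheaf of functions of absolute value $<1$ on $\bB^d$ has vanishing $H^i$. Hence $\fm$ kills $H^i(\bB^d,\cO^+)$.
\item[(2)]
If $U$ is a smooth affinoid, some non-zero element of $C^\circ$ kills $H^i(U,\cO^+)$.
\end{itemize}
\end{theo}

\begin{lem}\label{lem.finiteflat}
If $\phi:U\to U_0$ is a finite flat morphism of reduced affinoids, then $R^i\phi_*\cO^+=0$ for $i>0$.
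\end{lem}
\begin{proof}
Let $W\subset U_0$ be an affinoid subdomain. The group $H^i(\phi^{-1}W,\cO^+)$ is the direct limit of the groups $H^i(\mathfrak U,\cO)$ over the admissible formal models $\mathfrak U$ of $\phi^{-1}W$. Cofinally many $\mathfrak U$ are proper over a model $\mathfrak W$ of $W$. By the flattening theorem \cite[Theorem 4.1]{BL}, after admissible blow-ups we may assume that $\mathfrak U\to\mathfrak W$ is also flat. It is then finite. So each class vanishes over the members of an affine covering of $\mathfrak W$.
\end{proof}

Let $A=C^\circ[X_1,\dots,X_N]/I$ be an integral domain, flat over $C^\circ$, such that $A\otimes C$ is smooth of dimension $d$. Let $\Jac(A)$ be the $d$-th Fitting ideal of $\Omega_{A/C^\circ}$. Put
\[
U_A=\{|X_1|\leq 1,\dots,|X_N|\leq 1\}\subset\Spec(A\otimes C)^{\an}.
\]

\begin{theo}\label{thm.jac}
The ideal $\fm\cdot\Jac(A)$ kills $H^i(U_A,\cO^+)$ for all $i>0$.
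\end{theo}
\begin{proof}
The ideal $\Jac(A)$ is generated by the determinants
\[
j=\det\frac{\partial(f_1,\dots,f_{N-d},T_1,\dots,T_d)}{\partial(X_1,\dots,X_N)},
\]
where $f_l\in I$ and the $T_l$ are linear forms in $X$ over $C^\circ$. The algebra $A\otimes\kappa$ has dimension $\leq d$. By Noether normalization it is finite over $\kappa[T]$ whenever the coefficients of the $T_l$ reduce to a point of a certain dense open subset of $\kappa^{dN}$. The determinant $j$ has degree $\leq 1$ in each of these coefficients, and $\kappa$ is infinite. By interpolation, the determinants attached to such $T$ already generate $\Jac(A)$. We fix one of them.

The completion of $A$ is then finite over $C^\circ\langle T\rangle$. So $\phi=(T_1,\dots,T_d):U_A\to\bB^d$ is finite. It is flat, because both spaces are smooth of pure dimension $d$.

For each $g\in\{f_1,\dots,f_{N-d},T_1,\dots,T_d\}$ write
\[
g(X)-g(X')=\sum_la_{gl}(X,X')(X_l-X'_l).
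\]
Let $\Delta=\sum_{q=1}^mb_q\otimes b'_q$ be the image of $\det(a_{gl})$ in $A\otimes_{C^\circ[T]}A$. By Cramer's rule $\Delta$ kills all $X_l\otimes 1-1\otimes X_l$. The multiplication map $\mu$ sends $\Delta$ to $j$.

Let $W\subset\bB^d$ be an affinoid subdomain and put $P=\cO(\phi^{-1}W)$. This is a finite projective $\cO(W)$-algebra generated by the $X_l$. For $s\in P$, multiplication by $(1\otimes s)\Delta$ on $P\otimes_{\cO(W)}P$ is the map $z\mapsto\mu(z)\,s\Delta$, where $P$ acts through the left factor. Computing its trace over $P$ in two ways gives
\[
j\,s=\sum_qb_q\,\Tr_{P/\cO(W)}(b'_qs).
\]
The trace preserves $\cO^+$, as one sees at classical points. So multiplication by $j$ on $\phi_*\cO^+$ factors through the sheaf $(\cO^+_{\bB^d})^m$. By Lemma \ref{lem.finiteflat} and Theorem \ref{thm.vdP}(1), $\fm j$ kills $H^i(\bB^d,\phi_*\cO^+)=H^i(U_A,\cO^+)$.
\end{proof}

To apply Theorem \ref{thm.ALU} at an arbitrary point we need a description of germs.

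\begin{lem}\label{lem.germ}
Let $x$ be a point of a smooth $C$-analytic space $X$. Then $(X,x)$ is isomorphic to the germ of $(Z\times\bA^e)^{\an}$ at a point $(z,0)$, where $Z$ is a smooth integral affine variety and $z\in Z^{\an}$ lies over the generic point of $Z$.
\end{lem}
\begin{proof}
By \cite[Theorem 3.4.1]{Be}, a germ $(X,x)$ which is \'etale over a germ $(Y,y)$ is determined by the extension $\mathcal H(x)/\mathcal H(y)$ of completed residue fields. Choose an \'etale map to $\bA^{n,\an}$ near $x$, and let $y$ be the image of $x$. The field $\mathcal H(y)$ is the completion of the residue field of a point of the scheme $\bA^n$. By Krasner's lemma, $\mathcal H(x)$ comes from a finite separable extension of that residue field, hence from a scheme \'etale over $\bA^n$. So we may assume that $X$ is the analytification of a smooth variety.

Let $Z$ be the closure of the scheme point below $x$. After shrinking, $Z$ is smooth and affine, and is cut out by the last $e$ members of a system of \'etale coordinates. Then $X$ and $Z\times\bA^e$ are both \'etale over $\bA^n$, and have the same completed residue field at $x$. We apply the same theorem again.
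\end{proof}

In the situation of the lemma, $(z,0)$ has a basis of neighborhoods of the form
\begin{equation}\label{eq.nbhd}
W(h)\times\bB^e,\qquad W(h)=\{|h_1|\leq 1,\dots,|h_m|\leq 1\}\subset W^{\an}.
\end{equation}
Here $W\subset Z$ is a dense affine open subset, the $h_l$ generate $\cO(W)$ and satisfy $|h_l(z)|<1$, and the coordinates on $\bA^e$ have been rescaled.
\medbreak

\noindent
{\it Proof of Theorem \ref{thm.acyclic}.}
We may assume that $c\neq 0$ and that $U$ is of the form \eqref{eq.nbhd}. Let $K=C(Z)$, with the valuation $v$ given by $z$. Choose $\eps>0$ with $6\eps\leq v(c)$, and $c_0\in C$ with $0<v(c_0)\leq v(h_l)$ for all $l$.

By Theorem \ref{thm.ALU} there is a model $A_0=C^\circ[a_1,\dots,a_N]$ with $v(\Jac(A_0))<\eps$, such that the $h_l/c_0$ are among the $a_i$. Take $c_1\in C$ with $0<v(c_1)\leq v(c_0)$ and put
\[
A_1=C^\circ[c_1a_1,\dots,c_1a_N].
\]
Then $A_1$ contains the $h_l$. A relation $f(a)=0$ of degree $\leq D$ yields the relation $c_1^Df(X/c_1)$ between the $c_1a_i$, whose gradient is $c_1^{D-1}$ times that of $f$. So if $v(c_1)$ is small enough, there is still some $j\in\Jac(A_1)$ with $v(j)<\eps$.

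Choose $c_2\in C$ with $v(j)<v(c_2)<\eps$, and put $s=c_2/j$ and $A=A_1[s]$. The relation $js=c_2$ shows that $j^2\in\Jac(A)$. Hence
\[
c_2^2=j^2s^2\in\Jac(A).
\]
In particular $A\otimes C$ is smooth. Apply Theorem \ref{thm.jac} to the polynomial ring in $e$ variables over $A$. We find that $H^i(U_A\times\bB^e,\cO^+)$ is killed, for all $i>0$, by every element of $C^\circ$ of value $\geq 3\eps$. By the long exact sequence, $c$ kills $H^i(U_A\times\bB^e,\cO^+/\pi)$ for $i>0$ as well.

Since $A$ contains the $h_l$, there is a birational morphism $\Spec(A\otimes C)\to W$ which maps $U_A$ into $W(h)$. On analytifications it is an isomorphism over a neighborhood of $z$. The point above $z$ is interior to $U_A$, because all the generators $c_1a_i$ and $s$ have positive value. Hence for every small enough neighborhood $U'$ of $x$ the inclusion $U'\subset U$ factors as
\[
U'\to U_A\times\bB^e\to U .
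\]
The theorem follows. $\square$

\section{Finiteness of integral cohomology}\label{finiteness}

\noindent
Let $X$ be a smooth proper rigid space over $C$, viewed as a compact Berkovich space without boundary. For domains $U',U\subset X$ we write $U'\Subset U$ if $U'$ lies in the topological interior of $U$.

The almost finitely generated $C^\circ$-modules form a Serre subcategory. Stability under quotients and extensions is immediate, and stability under submodules reduces to the fact that every ideal of $C^\circ$ is almost finitely generated. Note also that $M$ is almost finitely generated as soon as $cM$ is so for all $c\in\fm$.

\begin{prop}\label{prop.compact}
Let $0\neq\pi\in\fm$ and $\cF=\cO^+/\pi$. For $U'\Subset U$ and $i\geq 0$, the image of
\[
H^i(U,\cF)\to H^i(U',\cF)
\]
is almost finitely generated.
\end{prop}
\begin{proof}
We use induction on $i$. Fix $c\in\fm$. It suffices to show that $c$ times the image is almost finitely generated.

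Let $i=0$ and $x\in U'$. By Theorem \ref{thm.acyclic} and \eqref{eq.nbhd} there is an affinoid neighborhood $U_x\subset U$ of $x$ with the following properties:
\begin{itemize}
\item
$c$ kills $H^1(U,\cO^+)\to H^1(U_x,\cO^+)$,
\item
$\cO(U_x)$ has affinoid generators $h_1,\dots,h_m$ with $|h_l(x)|<1$.
\end{itemize}
By the first property, for every $s\in H^0(U,\cF)$ the section $cs|_{U_x}$ lifts to $\cO^+(U_x)$. Choose $c_0\in\fm$ with $|h_l(x)|<|c_0|$ for all $l$, and let $U'_x\subset U_x$ be the neighborhood where all $|h_l|\leq|c_0|$. As $U_x$ is reduced, $\cO^+(U_x)$ is contained in $\pi^{-a}$ times the image of $C^\circ\langle h\rangle$, for some $a$. Monomials in $h$ of large degree lie in $\pi^{a+1}\cO^+(U'_x)$. So the image of $\cO^+(U_x)$ in $\cO^+(U'_x)/\pi$ is a submodule of a finitely generated module, and is therefore almost finitely generated. Finitely many $U'_x$ cover $U'$, and $H^0(\bigcup U'_x,\cF)$ embeds in $\prod H^0(U'_x,\cF)$. This settles the case $i=0$.

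Let $i>0$. By Theorem \ref{thm.acyclic}, each $x\in U'$ has neighborhoods
\[
U_x^{(i)}\Subset\dots\Subset U_x^{(1)}\Subset U_x^{(0)}\subset U
\]
such that $c$ kills $H^i(U,\cF)\to H^i(U_x^{(0)},\cF)$. Choose finitely many $x$ such that the $U_x^{(i)}$ cover $U'$, and let $U^{(s)}$ be the union of the corresponding $U_x^{(s)}$. The \v Cech spectral sequence gives a filtration
\[
0=F^{i+1}_s\subset F^i_s\subset\dots\subset F^1_s\subset H^i(U^{(s)},\cF),
\]
compatible with restriction from $s$ to $s+1$. Here $F^1_s$ is the kernel of the map to $\prod_xH^i(U_x^{(s)},\cF)$, and $F^a_s/F^{a+1}_s$ is a subquotient of
\[
\prod_{x_0,\dots,x_a}H^{i-a}\big(U_{x_0}^{(s)}\cap\dots\cap U_{x_a}^{(s)},\cF\big).
\]
The relation $\Subset$ is preserved by finite intersections. By the induction hypothesis, for $a\geq 1$ the map $F^a_s/F^{a+1}_s\to F^a_{s+1}/F^{a+1}_{s+1}$ has almost finitely generated image. In the quotient category by the almost finitely generated modules, restriction therefore maps $F^a_s$ into $F^{a+1}_{s+1}$. So $F^1_0\to F^1_i$ has almost finitely generated image. Finally $c\,H^i(U,\cF)$ maps into $F^1_0$, and $U'\subset U^{(i)}$.
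\end{proof}

\begin{lem}\label{lem.bounded}
The torsion submodule of $H^i(X,\cO^+)$ is killed by a non-zero element of $C^\circ$, and the quotient by it is almost finitely generated.
\end{lem}
\begin{proof}
Take a finite affinoid covering of $X$. By Theorem \ref{thm.vdP}(2), the map from the \v Cech cohomology of $\cO^+$ to $H^i(X,\cO^+)$ has kernel and cokernel killed by a non-zero element of $C^\circ$. The \v Cech complex of $\cO^+$ is the unit ball in the \v Cech complex of $\cO$. The latter is a complex of Banach spaces whose cohomology $H^*(X,\cO)$ is finite-dimensional \cite{Ki}. By the open mapping theorem its differentials are strict with closed image. Hence the \v Cech cohomology of $\cO^+$ has bounded torsion and bounded image in $H^i(X,\cO)$. The same then holds for $H^i(X,\cO^+)$. A bounded submodule of $H^i(X,\cO)$ lies in a finitely generated one, so it is almost finitely generated.
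\end{proof}

\noindent
{\it Proof of Theorem \ref{thm.fin}.}
Proposition \ref{prop.compact} with $U'=U=X$ shows that $H^i(X,\cO^+/\pi)$ is almost finitely generated for all $0\neq\pi\in\fm$. Let $M$ be the torsion submodule of $H=H^i(X,\cO^+)$. By Lemma \ref{lem.bounded} we can choose $\pi$ with $\pi M=0$. Then $M\cap\pi H=0$, and we get injections
\[
M\hookrightarrow H/\pi H\hookrightarrow H^i(X,\cO^+/\pi).
\]
So $M$ is almost finitely generated. By Lemma \ref{lem.bounded} the same is true of $H/M$, and hence of $H$. $\square$

\end{document}
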